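# Multi-time Distribution of Stationary Open TASEP and Last Passage Percolation on a Strip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the totally asymmetric simple exclusion process (TASEP) on an interval with two open boundaries, equivalently exponential last passage percolation on a strip. We find the joint law of the heights at the two boundaries at any finite number of times, for every deterministic initial condition and for the stationary one. Under the critical scaling, with stationary or narrow wedge data, the joint distribution functions converge to explicit limits depending on two boundary parameters. These limits should be the multi-time boundary distributions of the KPZ fixed point on an interval.

## 1. Introduction

Random interfaces in the Kardar–Parisi–Zhang (KPZ) class fluctuate on the scale $t^{1/3}$ and are correlated over distances $t^{2/3}$. Their limit laws are universal, but depend on the geometry. On the line they are described by the KPZ fixed point [MQR]. On a ring of length $L$ the natural time scale is $L^{3/2}$, and the joint law at several times was found by Baik and Liu [BL2].

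Much is now known for a single boundary. Stationary measures of half-space models were built in [BC] and classified for geometric last passage percolation (LPP) in [DSY]. The half-space KPZ fixed point and directed landscape were constructed in [Zh, DZ]. The stationary one-point law at the boundary was computed in [BFO] for product data, and by Zeng [Ze] for the two-parameter family. With two boundaries the stationary measures are also explicit [DEHP, BCY], but much less is known about the dynamics.

In this paper we keep both boundaries and compute the finite-dimensional distributions of the two boundary height processes. We then pass to the limit on the time scale $L^{3/2}$, on which the two boundaries interact.

### 1.1. Open TASEP and last passage percolation on a strip

Fix $L\ge1$ and $\alpha,\beta>0$. A configuration is an element $\eta\in\{0,1\}^L$, and $|\eta|$ is its number of particles. Each particle jumps one step to the right at rate $1$ if that site is empty. A particle enters at site $1$, if it is empty, at rate $\alpha$. A particle at site $L$ exits at rate $\beta$. We write $\pi$ for the invariant law, and *stationary* means $\eta_0\sim\pi$.

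Let $k_t$ be the number of exits during $[0,t]$. The heights at the exit and at the entrance are
$$H^0_t=k_t,\qquad H^1_t=k_t+|\eta_t|.$$

For the LPP description, let
$$G(i,j)=\omega_{i,j}+\max\big(G(i-1,j),G(i,j-1)\big),\qquad 1\le j\le i\le j+L,$$
with $G=0$ outside this strip. The weights are independent exponentials, of rate $\beta$ on $i=j$, rate $\alpha$ on $i=j+L$, and rate $1$ elsewhere. From the full configuration, $G(j,j)$ is the time of the $j$-th exit and $G(j+L,j)$ is the time of the $j$-th entry. The full configuration is thus the narrow wedge at the exit. Other configurations correspond to starting the paths from a down-right curve.

### 1.2. Phase diagram

The stationary system has a low density phase $\alpha<\min(\beta,\frac12)$, a high density phase $\beta<\min(\alpha,\frac12)$, and a maximal current phase $\alpha,\beta>\frac12$ [DEHP]. At finite size we assume
$$\alpha\ne\tfrac12,\qquad\beta\neq\tfrac12,\qquad\alpha+\beta\ne1. \tag{1.1}$$
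Probabilities are continuous in $(\alpha,\beta)$, so the excluded values are obtained as limits.

For the asymptotics we let $\alpha,\beta\in(0,1]$ depend on $L$, with
$$u_L:=\sqrt L(2\alpha-1)\to u,\qquad v_L:=\sqrt L(2\beta-1)\to v, \tag{1.2}$$
where $u,v\in(-\infty,\infty]$ and none of $u$, $v$, $u+v$ is zero. Finite $u,v$ describe all three phases near the triple point. Fixed rates in the maximal current phase give $u=v=\infty$.

### 1.3. Main results

**Theorem 1.1.** *Assume (1.1). Let $0\le t_1\le\dots\le t_m$, $\epsilon_j\in\{0,1\}$ and $a_j\in\mathbb Z$, and let $\mathcal A=\bigcap_{j=1}^m\{H^{\epsilon_j}_{t_j}\ge a_j\}$.*

1. *(Deterministic data) For every configuration $\eta$, we have $\mathbb P_\eta(\mathcal A)=\mathbf I[F_\eta]$.*
2. *(Stationary data) We have $\mathbb P_\pi(\mathcal A)=\mathbf I[\Theta]$.*

*The $m$-fold contour integral $\mathbf I$ and the functions $F_\eta,\Theta$ are given in Definition 3.1.*

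The formula reveals a symmetry of Burke type.

**Corollary 1.2.** *For all $L,\alpha,\beta$, the point process of entry times and the point process of exit times of the stationary open TASEP have the same law.*

For the scaling limit, put
$$\mathfrak h_L(\epsilon,\tau)=\frac{H_t^\epsilon-t/4-\epsilon L/2}{\sqrt L},\qquad t=4\tau L^{3/2}.$$

**Theorem 1.3.** *Assume (1.2). Let $0<\tau_1<\dots<\tau_m$, $\epsilon_j\in\{0,1\}$ and $\mathbf h\in\mathbb R^m$, and let $\mathcal A_L=\bigcap_j\{\mathfrak h_L(\epsilon_j,\tau_j)\ge h_j\}$.*

1. *(Stationary data) We have*
$$\lim_{L\to\infty}\mathbb P_\pi(\mathcal A_L)=-\sum_{j=1}^m\partial_{h_j}\Psi(\mathbf h).$$
*The variables $\mathfrak h_L(\epsilon_j,\tau_j)$ are tight, so they converge jointly in law.*
2. *(Narrow wedge) We have $\lim_{L\to\infty}\mathbb P_{\rm full}(\mathcal A_L)=\Xi(\mathbf h)$. The variables $\mathfrak h_L(0,\tau_j)$ are tight.*

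*The entire functions $\Psi$ and $\Xi$ are given in Definition 3.2.*

We do not treat interior points of the interval, or the limit on the lines $u=0$, $v=0$ and $u+v=0$. In part (2) we do not prove tightness at the entrance.

We now place these results in the literature. The Bethe ansatz for the spectrum of the open process goes back to de Gier and Essler [dGE]. Lazarescu and Mallick [LM] gave a formula for the long-time cumulants of the current. Crampé and Nepomechie [CN] proposed decoupled Bethe equations, which Godreau and Prolhac [GP] used to study the spectral gaps. Our equation (2.1) is of this form.

Closest to this paper is the work of Prolhac [P2]. For $\alpha=\beta=1$ he found numerically the parity rule for choosing roots, and conjectured formulas for the overlaps that govern the one-time law. On the ring, one-time laws are due to [P1, BL1, Li] and multi-time laws to [BL2]. Our nested contours and the shape of our series are modelled on [BL2]. The survey of finite geometries in [ACS] lists only tail estimates and non-rigorous cumulant formulas for the interval. We know of no published formula for a joint law at two or more times with two open boundaries.

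### 1.4. Our strategy

We first build eigenfunctions $F_\eta$ of the process from operators $\psi(f)$ that exchange a Bethe root $w$ with $1-w$. These operators satisfy Clifford relations. The construction was suggested by the Schütz determinant [S], its Pfaffian half-space version [dGMRW], and the neutral fermion description of Schubert calculus on the Lagrangian Grassmannian [KT, I]. No result from these papers is used.

On the eigenfunctions, time evolution is multiplication by a scalar. The main step is to show that multiplication by the indicator of $\{H^\epsilon\ge a\}$ becomes a Cauchy integral, whose kernel is the square root of a resultant. Alternating the two operations gives Theorem 1.1. The kernel changes by explicit factors when roots are exchanged, and this leads to a series that converges term by term.

### 1.5. Outline

Section 2 fixes notation and Section 3 defines the distribution functions. Section 4 constructs the eigenfunctions. Section 5 constructs the projections and proves Theorem 1.1 (1). Section 6 proves Theorem 1.1 (2) and Corollary 1.2. Section 7 proves Theorem 1.3. Appendix A checks the formula for $L=1,2$.

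## 2. Basic notations

Let $n=L+2$. We write $\bar w=1-w$, $\bar f(w)=f(\bar w)$ and $s=w\bar w$, so that $1-4s=(2w-1)^2$. The bar never denotes complex conjugation. Put
$$q_z(s)=s^L(s-\alpha\bar\alpha)(s-\beta\bar\beta)-z(1-4s).\tag{2.1}$$
The value $q_z(\frac14)$ is nonzero and independent of $z$.

Call $z\ne0$ *regular* if $q_z$ has simple zeros. All but finitely many $z$ are regular. For regular $z$, the solutions $w$ of $q_z(w\bar w)=0$, called *roots*, form $n$ pairs $\{w,\bar w\}$. A *selection over $z$* is a set $W$ containing one root from each pair. For $a\in W$, the *flip* $W^a$ replaces $a$ by $\bar a$, and $W^{a,b}$ denotes two flips.

With $P_W(x)=\prod_{w\in W}(x-w)$ we have
$$P_W(x)P_W(\bar x)=q_z(x\bar x),\qquad P_W(0)P_W(1)=-z. \tag{2.2}$$
Let $W_*$ be the multiset $(1,\dots,1,\alpha,\beta)$ of size $n$, with polynomial $P_*$. By (2.2), $\sigma(W)=P_W(\frac12)/P_*(\frac12)$ equals $\pm1$. We call $W$ *even* or *odd* accordingly. A flip changes the parity. By (1.1), for small $z$ there is a unique selection $W_0(z)$ close to $W_*$. It is even, and its symmetric functions are holomorphic at $z=0$.

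Define
$$E(W)=\tfrac12\Big(\sum_{w\in W}w-L-\alpha-\beta\Big),\qquad g(W)=\frac1{\alpha\beta}\prod_{w\in W}w,\qquad D(W)=\prod_{\{w,w'\}\subset W}(w+w'-1).$$
At $W_*$ these equal $0$, $1$ and $D_*=(\alpha\beta)^L(\alpha+\beta-1)\neq0$.

For a function $f$ on the roots and a function $\Phi$ on the selections over $z$, put
$$(\psi(f)\Phi)(W)=\sum_{w\in W}\frac{f(w)}{\partial P_W(w)}\,\Phi(W^w),\qquad \operatorname{Tr}\Phi=\sum_W\frac{\Phi(W)}{D(W)} . \tag{2.3}$$
Here $\partial$ denotes the derivative, and the trace runs over both parities. We identify a function of $W$ with the operator of multiplication by it. We write $[w^{-1}]f$ for the coefficient of $w^{-1}$ in the expansion of $f$ at infinity.

## 3. Definition of distribution functions

### 3.1. Finite time distribution

Let
$$f_{i,x}(w)=\frac{(w-\alpha)(w-\bar\alpha)(w-\beta)}{\alpha(2w-1)}\,w^{x+i-1}(w-1)^{L-i},\qquad \theta_{W'}(w)=\frac{\prod_{w'\in W'}(w+w'-1)}{2w-1}.$$
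For a configuration $\eta$ with particles at $x_1>\dots>x_N$, and for even selections $W,W'$, set
$$F_\eta=\psi(f_{1,x_1})\cdots\psi(f_{N,x_N})1,\qquad K(\cdot,W')=\psi(\theta_{W'}w^{n-1})\cdots\psi(\theta_{W'}w)\,\psi(\theta_{W'})1 .$$
By Lemma 4.2 these are polynomials in the roots, so they make sense at $W_*$. Put $T=F_{\rm full}$ and $S=Tg^{-L}$. Section 5 gives product formulas for $K$ and $T$.

**Definition 3.1.** Let $t_0=a_0=\epsilon_0=0$, and write $\Delta t_j=t_j-t_{j-1}$ and similarly for the other sequences. Define
$$\mathbf I[\Phi]=\oint\!\cdots\!\oint\sum_{W_1,\dots,W_m}\Phi(W_1)\prod_{j=1}^m\frac{K(W_j,W_{j+1})}{D(W_j)}\,\frac{e^{\Delta t_jE(W_j)}}{g(W_j)^{\Delta a_j}S(W_j)^{\Delta\epsilon_j}}\,\frac{dz_j}{2\pi{\rm i}\,(z_j-z_{j+1})}.$$
Here $W_j$ runs over the even selections over $z_j$, with $z_{m+1}=0$ and $W_{m+1}=W_*$. The contours are any circles $|z_1|>\dots>|z_m|>0$ consisting of regular points. Finally, with $\dot g=\frac d{dz}g(W_0(z))|_{z=0}$, which is nonzero by Lemma 6.1, define
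$$\Theta(W)=\frac{(g(W)-1)\,K(W,W_*)}{\dot g\,z\,D_*}.$$

### 3.2. Asymptotic limits

With the convention $1/\infty=0$, let
$$\varphi(\xi)=\frac{\xi^2e^{\xi^2}}{(1-\xi^2/u^2)(1-\xi^2/v^2)},\qquad\varsigma(\xi)=\frac{\xi e^{\xi^2/2}}{(1+\xi/u)(1-\xi/v)}.$$

Let $\Gamma=-\Gamma$ be a simple upward contour that agrees with the imaginary axis outside a compact set. We require the finite values among $u,v$ to lie in the region $\Omega$ to its right. For $u,v>0$ the imaginary axis itself will do. Let $\Gamma'$ be a contour slightly to the left of $\Gamma$, at positive distance and vertical outside a compact set, with no pole of $\varphi$ on or between the two contours.

Fix $r>0$ so small that $r\sup|\varphi|<1$ on and between the contours, and that all finite critical values of $\varphi$ have modulus less than $1/r$. This is possible because $\varphi'/\varphi$ is rational. For $|\mathsf z|,|\mathsf z'|\le r$, put $\ell_{\mathsf z}=\log(1-\mathsf z\varphi)$ and
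$$A_1(\mathsf z)=\int_\Gamma\ell_{\mathsf z}(\xi)\frac{d\xi}{2\pi{\rm i}},\qquad A_2(\mathsf z)=\int_\Gamma\xi^2\ell_{\mathsf z}(\xi)\frac{d\xi}{2\pi{\rm i}},\qquad\kappa=-\int_\Gamma\varphi(\xi)\frac{d\xi}{2\pi{\rm i}},$$
$$Q_{\mathsf z}(\xi)=\exp\int_\Gamma\frac{\ell_{\mathsf z}(\zeta)}{\xi-\zeta}\frac{d\zeta}{2\pi{\rm i}}\quad(\xi\in\Omega),\qquad B(\mathsf z,\mathsf z')=\frac12\int_\Gamma\int_{\Gamma'}\frac{\ell_{\mathsf z}(\xi)\ell_{\mathsf z'}(\zeta)}{(\xi-\zeta)^2}\frac{d\zeta}{2\pi{\rm i}}\frac{d\xi}{2\pi{\rm i}}. \tag{3.1}$$
We set $Q_{\mathsf z}(\infty)=1$, and powers of $Q_{\mathsf z}$ are taken through this exponential.

Let $\tau_0=h_0=\epsilon_0=0$ and $\mathsf z_0=\mathsf z_{m+1}=0$. Define
$$\mathcal C=\prod_{j=1}^m\frac{e^{B(\mathsf z_j,\mathsf z_j)-B(\mathsf z_j,\mathsf z_{j+1})}}{\mathsf z_j-\mathsf z_{j+1}}\Big(\frac{Q_{\mathsf z_j}(v)}{Q_{\mathsf z_j}(u)}\Big)^{\Delta\epsilon_j/2}e^{-\Delta\tau_jA_2(\mathsf z_j)-\Delta h_jA_1(\mathsf z_j)},$$
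$$\mathsf w_j(\xi)=\frac{Q_{\mathsf z_j}(\xi)^2}{Q_{\mathsf z_{j-1}}(\xi)Q_{\mathsf z_{j+1}}(\xi)}\,\frac{\varphi(\xi)}{2\xi\varphi'(\xi)}\,\varsigma(\xi)^{-\Delta\epsilon_j}\,e^{\frac23\Delta\tau_j\xi^3+2\Delta h_j\xi},$$
$$\gamma_j=\Big(1-\frac{\mathsf z_{j-1}}{\mathsf z_j}\Big)\Big(1-\frac{\mathsf z_{j+1}}{\mathsf z_j}\Big)(-\mathsf z_j)^{-\Delta\epsilon_j}.$$
For a function $\chi$, put
$$\mathcal D[\chi]=\sum_{X_1,\dots,X_m}\prod_{\xi\in X_1}\chi(\xi)\prod_{j=1}^m\Bigg[\gamma_j^{|X_j|/2}\prod_{\xi\in X_j}\mathsf w_j(\xi)\prod_{\{\xi,\xi'\}\subset X_j}\Big(\frac{\xi-\xi'}{\xi+\xi'}\Big)^2\prod_{\xi\in X_j,\ \xi'\in X_{j+1}}\frac{\xi+\xi'}{\xi-\xi'}\Bigg].$$
Here $X_j$ runs over the finite subsets of even size of $\{\xi\in\Omega:\mathsf z_j\varphi(\xi)=1\}$, and $X_{m+1}=\emptyset$.

**Definition 3.2.** On circles $|\mathsf z_j|=r_j$ with $r>r_1>\dots>r_m>0$, define
$$\Psi(\mathbf h)=\oint\!\cdots\!\oint\frac{\mathcal C\,\mathcal D[1]}{\kappa\,\mathsf z_1}\prod_j\frac{d\mathsf z_j}{2\pi{\rm i}},\qquad\Xi(\mathbf h)=\oint\!\cdots\!\oint\frac{\mathcal C}{Q_{\mathsf z_1}(v)}\,\mathcal D\Big[\frac{1+\xi/v}{1-\xi/v}\Big]\prod_j\frac{d\mathsf z_j}{2\pi{\rm i}}.$$

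**Remark 3.3.** The constant $\kappa$ is nonzero. Partial fractions give
$$\kappa=u^2v^2\,\frac{\phi(u)-\phi(v)}{u^2-v^2},\qquad \phi(u)=\int_\Gamma\frac{u^2e^{\xi^2}}{u^2-\xi^2}\frac{d\xi}{2\pi{\rm i}}=\frac u2e^{u^2}\operatorname{erfc}(u).$$
We have $\phi'>0$ on $\mathbb R$, by the integral for $u>0$ and by the closed form for $u\le0$. In the degenerate cases, $\kappa$ equals $u^3\phi'(u)/2$ if $u=v<\infty$, equals $u^2(\phi(\infty)-\phi(u))$ if only $v$ is infinite, and equals $1/(4\sqrt\pi)$ if both are infinite.

## 4. Eigenfunctions of the open TASEP

### 4.1. The operators $\psi$

**Lemma 4.1.** *The following hold over each regular $z$.*

(a) *The anticommutator $\{\psi(f),\psi(h)\}$ is the scalar $\sum_{w\in W}(f\bar h+\bar fh)(w)/\partial q_z(w\bar w)$. It vanishes if $f\bar h+\bar fh$ agrees on the roots with a polynomial in $w$ of degree at most $2L+1$.*

(b) *$g\,\psi(f)=\psi(fw/\bar w)\,g$, and $E\psi(f)=\psi(f)E+\psi((w-\frac12)f)$.*

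(c) *$\operatorname{Tr}(\Phi'\cdot\psi(f)\Phi)=\operatorname{Tr}(\Phi\cdot\psi(\bar f)\Phi')$.*

(d) *For rational $f$, the value $(\psi(f)1)(W)$ is $[w^{-1}](f/P_W)$ minus the residues of $f/P_W$ at the poles of $f$. It is zero if $f$ is a polynomial of degree at most $L$.*

*Proof.* Let $a\ne b\in W$ and $V=W\setminus\{a,b\}$. In $\psi(f)\psi(h)\Phi(W)$, the term that flips $a$ and then $b$ is
$$\frac{f(a)h(b)\,\Phi(W^{a,b})}{P_V(a)P_V(b)(a-b)(a+b-1)}.$$
It cancels the term of $\psi(h)\psi(f)\Phi(W)$ that flips $b$ and then $a$. The remaining terms flip the same pair twice, and $\partial P_W(w)\,\partial P_{W^w}(\bar w)=\partial q_z(w\bar w)$. This gives the formula in (a). The sum is a divided difference at $n$ values of $s$, so it vanishes on polynomials of degree at most $n-2=L$ in $s$.

Part (b) is immediate from (2.3). For (c), note that
$$D(W)\,\partial P_W(w)=(-1)^{n-1}D(W\setminus\{w\})\,\partial q_z(w\bar w),$$
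which is unchanged by flipping $w$. Part (d) is the residue theorem. ∎

Call a function on selections *polynomial* if it is the restriction of one symmetric polynomial in $n$ variables, the same for all $z$.

**Lemma 4.2.**

(a) *The functions $z,\sigma,E,g$ are polynomial. For a polynomial $p$, the operator $\psi(p/(2w-1))$ preserves polynomial functions.*

(b) *Suppose $\Phi$ is the restriction of a symmetric function that is holomorphic near every limit of selections as $z\to z_0$. Then $\operatorname{Tr}\Phi$ is holomorphic at $z_0$.*

*Proof.* The first claim follows from the definitions and (2.2). If $f$ is a polynomial, the poles of (2.3) at coinciding variables cancel in pairs. Since $(2w-1)^2$ divides $q_z(s)-q_z(\frac14)$, the function $1/(2w-1)$ agrees on the roots with a polynomial in $w$ and $z$. This proves (a).

For (b), put $s_i=w_i\bar w_i$. From $s_i-s_j=-(w_i-w_j)(w_i+w_j-1)$ we get
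$$\prod_{i<j}(s_i-s_j)\,\operatorname{Tr}\Phi=\pm\sum_W\Phi(W)\prod_{i<j}(w_i-w_j).$$
As a function of free variables, the right side is invariant under each $w_i\mapsto\bar w_i$. It is therefore holomorphic in the $s_i$. It is also antisymmetric, so it is divisible by their Vandermonde determinant, with a symmetric holomorphic quotient. ∎

We use the supremum norm for functions on the selections over $z$, and the associated operator norm.

**Lemma 4.3.** *Let $z\to\infty$ and $R=|z|^{1/(2L+2)}$.*

(a) *Uniformly in $W$, the quantities $|g|$, $|\partial P_W(w)|$ for $w\in W$, and $|P_W(c)|$ for fixed $c\ne\frac12$ are of exact order $R^{L+1}=|z|^{1/2}$. Also $|D|\asymp R^{n(n-1)/2}$.*

(b) *Let $h$ be a fixed rational function with at most a simple pole at $\frac12$, and with $h=O(w^{L+1+d})$ at infinity for some $d\geq0$. Then $\|\psi(h)\|=O(R^d)$.*

(c) *For two such functions with $d\le L$, the anticommutator is $O(1)$.*

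*Proof.* There are $2L+2$ roots of size $R$, at mutual distances of order $R$. The remaining pair satisfies $|2w-1|\asymp R^{-L-1}$. This gives (a) and (b).

In (c), $f\bar h+\bar fh$ is a rational function of $s$. It is $O(s^{2L+1})$ at infinity and has at most a simple pole at $\frac14$. The divided difference of $s^e$ with $e\le2L+1$ is a symmetric polynomial of degree at most $L$ in the zeros of $q_z$. It is independent of $z$, because $z$ enters only the last two coefficients of $q_z$. The divided difference of $1/(c-s)$ is $1/q_z(c)$. This is constant for $c=\frac14$. For any other $c$ it is $O(1/z)$, together with its derivatives in $c$. ∎

### 4.2. The eigenvalue relation

**Proposition 4.4.** *For each even $W$, the function $(\eta,k)\mapsto g(W)^kF_\eta(W)$ is an eigenfunction of the generator of $(\eta_t,k_t)$, with eigenvalue $E(W)$. Consequently*
$$\mathbb E_\eta\big[g^{k_t}F_{\eta_t}\big]=e^{tE}F_\eta,\qquad\text{and}\qquad F_\eta(W_*)=1. \tag{4.1}$$

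*Proof.* We have $wf_{i,x}=f_{i,x+1}$ and $(w-1)f_{i,x}=f_{i-1,x+1}$. On the roots,
$$f_{i,x}\bar f_{j,y}=\pm\alpha^{-2}z\,(s-\alpha\bar\alpha)\,w^{x+i-j-1}\bar w^{\,y+j-i-1}.$$
By Lemma 4.1 (a), $\psi(f_{i,x})$ and $\psi(f_{j,y})$ anticommute when $-y<j-i<x$ and $x+y\le2L+1$. In particular $\psi(f_{i,x})^2=0$ for $1\le x\le L$.

Write $f_i=f_{i,x_i}$. Moving $E$ to the right by Lemma 4.1 (b) gives
$$EF_\eta=\sum_{i=1}^N\psi(f_1)\cdots\psi((w-1)f_i)\cdots\psi(f_N)1+\psi(f_1)\cdots\psi(f_N)\big(E+\tfrac N2\big). \tag{4.2}$$
We match these terms with the possible moves. In each case $\eta'$ denotes the configuration after the move.

*Jumps.* If $x_i<L$ and site $x_i+1$ is empty, the $i$-th term is $F_{\eta'}-F_\eta$. If that site is occupied, then $(w-1)f_i=f_{i-1}$ and the term vanishes.

*Exit.* Suppose $x_1=L$. Then $(w-1)f_1=f_{\rm out}-\beta f_1$, where $f_{\rm out}=(w-\bar\beta)f_{1,L}$. On the roots,
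$$f_{\rm out}=\frac{(-1)^Lz(2w-1)}{\alpha(w-1)}.$$
Lemma 4.1 (d) and (2.2) then give, for both parities,
$$\psi(f_{\rm out})1=\frac{(-1)^{L+1}z}{\alpha P_W(1)}=\beta g. \tag{4.3}$$
Since $f_{\rm out}=f_{1,L+1}-\bar\beta f_{1,L}$, the operator $\psi(f_{\rm out})$ anticommutes with $\psi(f_2),\dots,\psi(f_N)$. Also $\psi(f_{i,x})g=-g\,\psi(f_{i-1,x})$. The two factors $(-1)^{N-1}$ cancel, so the first term of (4.2) is $\beta(gF_{\eta'}-F_\eta)$.

*Entry.* We have $P_*/P_W=1+2E/w+O(w^{-2})$, and
$$\frac{f_{i,1}}{P_W}=\frac{P_*}{P_W}\,\frac{w-\bar\alpha}{\alpha(2w-1)}\Big(\frac w{w-1}\Big)^i.$$
For $0\le i\le L$ the only finite pole of $f_{i,1}$ is at $\frac12$. Hence
$$\psi(f_{i,1})1=\frac{4E+2i+(2\alpha-1)(1-(-1)^i\sigma)}{4\alpha}.$$
At an even selection, the last term of (4.2) uses $E+\frac N2$ only where $\sigma=(-1)^N$. There it equals $\alpha\psi(f_{N,1})1$, so the term vanishes if $x_N=1$. If site $1$ is empty, then $N<L$, and it also equals $\alpha(\psi(f_{N+1,1})1-1)$. The term is then $\alpha(F_{\eta'}-F_\eta)$.

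This proves the eigenvalue relation. The first identity in (4.1) follows because $k_t$ is dominated by a Poisson variable. Letting $W=W_0(z)\to W_*$ shows that $\eta\mapsto F_\eta(W_*)$ is harmonic for a finite irreducible chain. It is therefore constant, and $F_\emptyset=1$. ∎

## 5. Finite time distribution from deterministic data

### 5.1. The kernel

Let $W$ and $W'$ be even selections over $z$ and $z'$. On the roots of $q_z$, (2.1) and (2.2) give
$$\theta_{W'}\bar\theta_{W'}=z'-z. \tag{5.1}$$

**Proposition 5.1.**

1. *$\psi(\theta_{W'}p)K(\cdot,W')=0$ for every polynomial $p$ of degree at most $L$.*
2. *If $z=z'$, then $K(W,W')=D(W)\mathbf 1\{W=W'\}$.*
3. *If $z\ne z'$ and $a\ne b\in W$, then $K(W^{a,b},W')=K(W,W')\,\dfrac{z'-z}{\theta_{W'}(a)\theta_{W'}(b)}$.*
4. *$K(W,W')^2=\prod_{w\in W}\theta_{W'}(w)$.*
5. *$K(W,W')=K(W',W)$.*

*Proof.* Write $\theta=\theta_{W'}$.

(1) By (5.1) and Lemma 4.1 (a), $\psi(\theta w^i)$ and $\psi(\theta w^j)$ anticommute whenever $i+j\le 2L+1$. For $i\le L$, the operator $\psi(\theta w^i)$ thus anticommutes with every factor of $K$. It is itself one of the factors, and it has square zero.

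(2) If $z=z'$, then $\theta$ vanishes at the roots outside $W'$. Each of the $n$ operators must therefore flip a new element of $W\cap W'$, which forces $W=W'$. Summing over the order of the flips gives
$$K(W',W')=\frac{\prod_{w\in W'}\theta(w)}{D(W')}\sum_{\rho\in S_n}\frac{\prod_kw_{\rho(k)}^{\,n-k}}{\prod_{k<l}(w_{\rho(k)}-w_{\rho(l)})}.$$
The sum is $1$ by the Vandermonde formula, and $\prod_{w\in W'}\theta(w)=D(W')^2$.

(3) If $\sum_{w\in V}p(w)c_w/\partial P_V(w)=0$ for all $p$ of degree at most $n-2$, then $c_w$ is independent of $w\in V$. By (1), $\theta(w)K(V^w,W')$ is therefore independent of $w\in V$. Take $V=W^a$, compare $w=\bar a$ with $w=b$, and use (5.1).

(4) By (3) and (5.1), the ratio $K^2/\prod_W\theta$ is the same for all even selections over $z$. It is thus a single-valued function of $z$. Near any $z\ne z'$ it is bounded, because (5.1) bounds $\theta$ away from zero. It tends to $1$ as $z\to z'$, by (2). At infinity, $|\theta|\asymp R^{L+1}$ at every root, while $\|K\|=O(R^{n(n-1)/2})$ by Lemma 4.3 (b). The ratio is therefore bounded, and by Liouville's theorem it equals $1$.

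(5) Properties (3) and (4), with analyticity in $z$, determine $K(\cdot,W')$ up to one global sign. The sign is fixed by $K(W,W')\to D(W')$ as $W\to W'$. The right side of (4) is symmetric in $W,W'$, because $\prod_{w\in W}(2w-1)$ is the same for all even selections. It therefore suffices to prove the analogue of (3) in the second variable.

Let $a\ne b\in W'$ and $W''=(W')^{a,b}$, and put
$$X(W)=K(W,W')\,\frac{z-z'}{\theta_W(a)\theta_W(b)}.$$
Flipping $c\in W$ multiplies $1/(\theta_W(a)\theta_W(b))$ by $\theta_{W'}(c)/\theta_{W''}(c)$. Hence $X$ satisfies (3) with $W''$ in place of $W'$. By (5.1) it also satisfies (4). So $X=\pm K(\cdot,W'')$.

To find the sign, let $U\to W'$ and flip the two elements of $U$ near $a$ and $b$. By (3) and (5.1), the value of $X$ at the flipped selection tends to
$$-D(W')\,\frac{\theta_{W''}(\bar a)\theta_{W''}(\bar b)}{\theta_{W'}(a)\theta_{W'}(b)}.$$
With $V=W'\setminus\{a,b\}$, the denominator is $(a+b-1)D(W')/D(V)$ and the numerator is $-(a+b-1)D(W'')/D(V)$. The limit is $D(W'')$, so the sign is positive. ∎

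By continuity, (3)–(5) remain true for $W'=W_*$ and $z'=0$.

### 5.2. Projection at the exit

For a function $\Phi$ on even selections, define
$$(\mathsf P\Phi)(W')=\oint\frac{dz}{2\pi{\rm i}\,(z-z')}\sum_{W\text{ even}}\frac{K(W,W')}{D(W)}\,\Phi(W),$$
where the contour is a circle $|z|>|z'|$ of regular points.

Let $\mathcal E$ be the linear span of the restrictions to even selections of the functions $\psi(h_1)\cdots\psi(h_d)1$. Here $d\ge0$, and each $(2w-1)h_i$ is a fixed polynomial of degree at most $2L+2$. Every $F_\eta$ lies in $\mathcal E$.

**Proposition 5.2.** *For $\Phi\in\mathcal E$ and $k\in\mathbb Z$, we have $\mathsf P(g^k\Phi)=\mathbf 1\{k\ge0\}\,g^k\Phi$.*

*Proof.* Let $K_+=\frac{1+\sigma}2K(\cdot,W')$ and $I(z)=\operatorname{Tr}(K_+g^k\Phi)$. By Lemma 4.2, $I$ is holomorphic for $z\ne0$, and it is entire if $k\ge0$. By Proposition 5.1 (2), $I(z')=(g^k\Phi)(W')$. The case $k\ge0$ is now Cauchy's formula.

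For $k<0$ it suffices to show that $I(z)\to0$ at infinity. Take $\Phi=\psi(h_1)\cdots\psi(h_d)1$. By Lemma 4.1 (b) and (c),
$$I(z)=\operatorname{Tr}\big(g^k\,\psi(\tilde h_d)\cdots\psi(\tilde h_1)K_+\big),\qquad\tilde h_i=\bar h_i\,(\bar w/w)^k.$$
Each $\tilde h_i$ is $O(w^{2L+1})$ at infinity and has at most a simple pole at $\frac12$. We claim that
$$\|\psi(\tilde h_d)\cdots\psi(\tilde h_1)K_+\|=O(\|K_+\|).$$

Write $\tilde h_d=\theta_{W'}p+\hat h$, with $\deg p\le L$ and $\hat h=O(w^L)$ at infinity. By Lemma 4.3 (b), $\|\psi(\hat h)\|=O(1)$. Move $\psi(\theta_{W'}p)$ to the right end, where it annihilates $K_+$. Each anticommutation produces a shorter product, with a coefficient that is $O(1)$ by Lemma 4.3 (c). The claim follows by induction on $d$.

Since $\|K_+\|=O(|D|)$, we conclude that $I(z)=O(|z|^{k/2})$. ∎

### 5.3. Projection at the entrance

Let
$$\vartheta(w)=\frac{w^L(w-\bar\alpha)(w-\beta)}{2w-1},\qquad\text{so that }\vartheta\bar\vartheta=-z\text{ on the roots.}$$

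**Lemma 5.3.** *For odd $V$, the quantity $\vartheta(w)T(V^w)$ is independent of $w\in V$. For even $W$,*
$$T(W)=\frac{K(W,W_*)}{D_*}\,\frac{P_*(\bar\beta)}{P_W(\bar\beta)}\ne0. \tag{5.2}$$

*Proof.* The factors of $T$ are $\psi(\alpha^{-1}\vartheta\,(w-\alpha)(w-1)^{L-i})$, for $1\le i\le L$. All operators $\psi(\vartheta p)$ with $\deg p\le L$ anticommute and have square zero. Hence $\psi(\vartheta p)T=0$ when $p(\alpha)=0$.

Lemma 4.1 (d) gives $\psi(\vartheta)1=\frac12(1+(-1)^L\sigma)$. Moving $\psi(\vartheta)$ through the $L$ factors shows that $\psi(\vartheta)T=0$ on odd selections. The first claim now follows as in Proposition 5.1 (3). It gives
$$T(W^{a,b})=T(W)\,\frac{-z}{\vartheta(a)\vartheta(b)}. \tag{5.3}$$

The right side of (5.2) obeys the same rule, by Proposition 5.1 (3). By Proposition 5.1 (4) it is locally bounded away from zero for $z\ne0$, and it has exact order $R^{L(L+1)/2}$ at infinity. Lemma 4.3 (b) gives $T=O(R^{L(L+1)/2})$. The ratio of the two sides of (5.2) is therefore a function of $z$ alone, holomorphic for $z\neq0$ and bounded at infinity. It tends to $1$ along $W_0(z)$ as $z\to0$, so it equals $1$. ∎

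**Lemma 5.4.** *For every $\eta$, the function $g^{L-|\eta|}F_\eta/T$ lies in $\mathcal E$.*

*Proof.* Fix $\nu$ with $\nu^2=-z$. Let $\hat T=T$ on even selections, and let $\hat T(V)=\vartheta(w)T(V^w)/\nu$ on odd ones. Then $\hat T(W^w)=\nu\hat T(W)/\vartheta(w)$ for both parities. As operators,
$$\psi(f)\hat T=\hat T\,\psi(\nu f/\vartheta)=\nu^{-1}\hat T\,\psi(f\bar\vartheta). \tag{5.4}$$

By Lemma 4.1 (a), $\{\psi(w^j),\psi(f_{i,x})\}$ is zero if $j+x\le L$, and is a nonzero constant if $j+x=L+1$. Also $\psi(w^j)1=0$ for $j\le L$. Applying $\psi(w),\psi(w^2),\dots,\psi(w^L)$ in turn therefore removes the factors of $F_{\rm full}$ one at a time, and leaves a nonzero constant $c$. On selections of parity $(-1)^L$, this computation uses $F_{\rm full}$ only at even selections. There (5.4) gives
$$c\,\nu^L/\hat T=\psi(w^L\bar\vartheta)\cdots\psi(w\bar\vartheta)1. \tag{5.5}$$

Now let $k=L-|\eta|$. By (4.3) and Lemma 4.1 (b),
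$$g^kF_\eta=\beta^{-k}\prod_{i=1}^{|\eta|}\psi\big(f_{i,x_i}(w/\bar w)^k\big)\prod_{j=k-1}^{0}\psi\big(f_{\rm out}(w/\bar w)^j\big)\,1.$$
We check that each of the $L$ functions here is $\vartheta$ times a polynomial of degree at most $L+1$. Up to constants, the polynomials are
$$(w-\alpha)\,w^{x_i+i-1-|\eta|}(w-1)^{|\eta|-i}\qquad\text{and}\qquad(w-\alpha)(w-\bar\beta)\,w^j(w-1)^{L-1-j},$$
where $x_i+i-1\ge|\eta|$ because the particles occupy distinct sites.

Call these polynomials $p_1,\dots,p_L$, with the constants absorbed. By (5.4), on even selections
$$g^kF_\eta/T=\psi(p_1)\cdots\psi(p_L)(\nu^L/\hat T).$$
This uses $\hat T$ only at parity $(-1)^L$. Substituting (5.5) finishes the proof. ∎

*Proof of Theorem 1.1 (1).* Proposition 5.2 and Lemma 5.4 show that, for $\epsilon\in\{0,1\}$,
$$S^\epsilon g^a\,\mathsf P\big(g^{-a}S^{-\epsilon}\cdot g^kF_\eta\big)=\mathbf 1\{k+\epsilon|\eta|\ge a\}\,g^kF_\eta. \tag{5.6}$$
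Let $\Phi_0=F_\eta$ and
$$\Phi_j=\mathbb E_\eta\Big[g^{k_{t_j}}F_{\eta_{t_j}}\prod_{i\le j}\mathbf 1\{H^{\epsilon_i}_{t_i}\ge a_i\}\Big].$$
These expectations converge absolutely and uniformly for bounded $z$. The Markov property, (4.1) and (5.6) give
$$\Phi_j=S^{\epsilon_j}g^{a_j}\,\mathsf P\big(g^{-a_j}S^{-\epsilon_j}e^{\Delta t_jE}\,\Phi_{j-1}\big).$$
Iterate this relation, and let the argument of $\Phi_m$ tend to $W_*$ along $W_0(z)$. At $W_*$ we have $g=S=1$, and every $F_\eta$ equals $1$. Thus $\mathbb P_\eta(\mathcal A)=\Phi_m(W_*)=\mathbf I[F_\eta]$. ∎

## 6. Finite time distribution from stationary data

**Lemma 6.1.** *If $W$ is a limit of even selections and $g(W)=1$, then either $W=W_*$ or $\operatorname{Re}E(W)<0$. Moreover $\dot g\ne0$.*

*Proof.* Let $F_{(x)}$ correspond to a single particle at $x$. On even selections, $F_{(x)}$ equals $[w^{-1}](f_{1,x}/P_W)$ plus a constant. This is a nonzero multiple of the coefficient of $w^{n-x}$ in $P_W$, plus a polynomial in the higher coefficients. The last two coefficients of $P_W$ are then determined by $g$ and by $P_W(\frac12)=P_*(\frac12)$. Hence $P_W$ is a polynomial function of $g,F_{(1)},\dots,F_{(L)}$.

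If $g=1$, then $(F_\eta)_\eta$ is an eigenvector of the generator of $\eta_t$, with $F_\emptyset=1$. So either $\operatorname{Re}E<0$, or $E=0$ and every $F_\eta$ equals $1$. In the second case $P_W=P_*$.

For $g$ near $1$, consider the generator of $\eta_t$ with exit transitions weighted by $g$. It has a simple eigenvalue near $0$, and the eigenvector normalized by $F_\emptyset=1$ is holomorphic in $g$. Along $W_0(z)$, the quantity $z=-P_W(0)P_W(1)$ is therefore a holomorphic function of $g$. Hence $\dot g\neq0$. ∎

**Proposition 6.2.** *On even selections, $\sum_\eta\pi(\eta)F_\eta=\Theta$.*

*Proof.* The product of $g(W)-1$ over the even selections is a polynomial in $z$, which is nonzero by Lemma 4.3 (a). By continuity we may take $W'$ over a regular $z'$ that is not one of its zeros. Write $g_1=g(W')$.

Start from the empty configuration. Subtracting (5.6) at $a+1$ from (5.6) at $a$, with $\epsilon=0$, gives
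$$\mathbb E_\emptyset\big[F_{\eta_t}(W')\mathbf 1\{k_t=a\}\big]=\oint\frac{dz}{2\pi{\rm i}\,(z-z')}\sum_{W\text{ even}}\frac{K(W,W')}{D}\,e^{tE}g^{-a}\Big(1-\frac{g_1}g\Big).$$
Choose the circle so large that $|g|\ge2$ on it, and sum over $a\ge0$:
$$\mathbb E_\emptyset F_{\eta_t}(W')=\oint\frac{dz}{2\pi{\rm i}}\sum_{W\text{ even}}\frac{(g-g_1)\,K(W,W')\,e^{tE}}{(z-z')(g-1)\,D}.$$

There is no pole at $z'$, by Proposition 5.1 (2). By Lemma 4.2 (b), the other poles lie among the finitely many points where some limit of even selections has $g=1$. Near each such point, group the selections according to their limit. There are three cases.

- A group whose limit has $g\ne1$ contributes a holomorphic function, by Lemma 4.2 (b).
- A group whose limit has $g=1$ and is not $W_*$ has $\operatorname{Re}E\le-c<0$ on a small circle, by Lemma 6.1. Its contribution vanishes as $t\to\infty$.
- The branch $W_0(z)$ gives a simple pole at $0$. Its residue is $(g_1-1)K(W_*,W')/(z'\dot gD_*)$, which is $\Theta(W')$.

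As $t\to\infty$, the left side tends to $\sum_\eta\pi(\eta)F_\eta(W')$. ∎

*Proof of Theorem 1.1 (2).* Average part (1) over $\eta\sim\pi$ and apply Proposition 6.2. ∎

*Proof of Corollary 1.2.* If all $\epsilon_j=0$, then $\mathbf I[\Theta]$ is built from $q_z,W_*,E,g,D,K$. Each of these is symmetric in $\alpha$ and $\beta$. The law of the stationary exit process is therefore unchanged when $\alpha$ and $\beta$ are exchanged. By continuity this also holds when (1.1) fails.

Reflecting the interval and exchanging particles with holes maps the exits of the $(\beta,\alpha)$ system to the entries of the $(\alpha,\beta)$ system. This proves the corollary. ∎

## 7. Asymptotic analysis

Assume (1.2) and take $L$ large. We use the variables
$$\xi=\sqrt L(2w-1),\qquad\mathsf z=\frac{4^{L+2}L}{u_L^2v_L^2}\,z,\qquad t_j=4\tau_jL^{3/2},\qquad a_j=\Big\lceil\frac{t_j}4+\frac{\epsilon_jL}2+h_j\sqrt L\Big\rceil,$$
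and we put $\tilde a_j=a_j-\epsilon_jL/2$. Then
$$\frac{q_z}{q_0}=1-\mathsf z\varphi_L(\xi),\qquad\varphi_L(\xi)=\frac{\xi^2(1-\xi^2/L)^{-L}}{(1-\xi^2/u_L^2)(1-\xi^2/v_L^2)}.$$
A superscript $L$ marks an object of Section 3.2 formed with $\varphi_L,u_L,v_L$ in place of $\varphi,u,v$.

### 7.1. Expansion around the stationary branch

We have $\varphi_L\to\varphi$ locally uniformly away from the poles. Far out in any vertical strip, $|\varphi_L(\xi)|\le C|\xi|^{-6}$ uniformly in $L$. It follows that, for $|\mathsf z|\le r$, we have $|\mathsf z\varphi_L|\le1-c$ on and between $\Gamma$ and $\Gamma'$, and all roots stay at distance at least $c$ from $\Gamma$. The roots $\xi_1,\dots,\xi_n$ in $\Omega$ therefore form the continuation of $W_0(z)$. Let $\xi_i^*$ be their values at $\mathsf z=0$, namely $\sqrt L,\dots,\sqrt L,u_L,v_L$.

The function $Q(\xi)=\prod_i(\xi+\xi_i)/(\xi+\xi^*_i)$ has no zero or pole in the closure of $\Omega$, and tends to $1$ at infinity. It satisfies $Q(\xi)Q(-\xi)=1-\mathsf z\varphi_L(\xi)$. Taking logarithms and applying Cauchy's formula shows that $Q=Q^L_{\mathsf z}$.

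Expand $\log Q$ at infinity, and evaluate it at $\xi=\sqrt L$. Since $\ell^L_{\mathsf z}$ is even, we obtain
$$E(W_0)=\frac1{4\sqrt L}\int_\Gamma\ell^L_{\mathsf z}\frac{d\xi}{2\pi{\rm i}},\qquad\log g(W_0)=\frac1{\sqrt L}\int_\Gamma\frac{\ell^L_{\mathsf z}}{1-\xi^2/L}\frac{d\xi}{2\pi{\rm i}}.$$
By dominated convergence, uniformly for $|\mathsf z|\le r$,
$$\sqrt L\log g(W_0)\to A_1,\qquad4L^{3/2}\big(E-\tfrac14\log g\big)(W_0)\to-A_2,\qquad B^L\to B. \tag{7.1}$$
Likewise $\dot gz=\kappa_L\mathsf z/\sqrt L$ with $\kappa_L\to\kappa$. Also $Q^L_{\mathsf z}\to Q_{\mathsf z}$, and the functions $(Q_{\mathsf z}^L)^{\pm1}$ are uniformly bounded at distance $c$ from $\Gamma$.

Define $\mathcal C^L$ and $\mathcal D^L$ with the following further replacements:
$$e^{\xi^2/2}\ \mapsto\ (1-\xi^2/L)^{-L/2},\qquad e^{-\Delta\tau_jA_2-\Delta h_jA_1}\ \mapsto\ \big(e^{\Delta t_jE}g^{-\Delta\tilde a_j}\big)(W_0),$$
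$$e^{\frac23\Delta\tau_j\xi^3+2\Delta h_j\xi}\ \mapsto\ \mathsf e_j(\xi):=e^{-\Delta t_j\xi/(2\sqrt L)}\Big(\frac{1+\xi/\sqrt L}{1-\xi/\sqrt L}\Big)^{\Delta\tilde a_j}.$$
All half-integer powers use the same determinations of $\log(1\pm\xi/\sqrt L)$, principal where these are defined. By (7.1), $\mathcal C^L\to\mathcal C$. Taylor expansion shows that $\mathsf e_j(\xi)\to e^{\frac23\Delta\tau_j\xi^3+2\Delta h_j\xi}$ locally uniformly.

**Lemma 7.1.** *The integrand of $\mathbf I[K(\cdot,W_*)/D_*]$, summed over the selections, is $\mathcal C^L\,\mathcal D^L[1]\prod_jd\mathsf z_j/(2\pi{\rm i})$. For $\mathbf I[T]$ the same holds with $\mathcal D^L[1]$ replaced by $\mathcal D^L\big[\frac{v_L+\xi}{v_L-\xi}\big]\big/Q^L_{\mathsf z_1}(v_L)$.*

*Proof.* We drop the superscript $L$. Each even selection is obtained from $W_0$ by flipping a set $X$ of even size.

*The term without flips.* Let $\mathsf c(\mathsf z)=\prod_iQ_{\mathsf z}(\xi_i^*)=g^LQ_{\mathsf z}(u_L)Q_{\mathsf z}(v_L)$. By (3.1) and the evenness of $\ell_{\mathsf z'}$,
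$$\sum_i\big(\log Q_{\mathsf z'}(\xi_i)-\log Q_{\mathsf z'}(\xi_i^*)\big)=\int_\Gamma\ell_{\mathsf z'}\,(\log Q_{\mathsf z})'\,\frac{d\xi}{2\pi{\rm i}}=-2B(\mathsf z',\mathsf z).$$
Proposition 5.1 (4), with the square root fixed by continuity from $\mathsf z=\mathsf z'=0$, now gives
$$K(W_0(z),W_0(z'))=D_*\sqrt{\mathsf c(\mathsf z)\mathsf c(\mathsf z')}\;e^{-B(\mathsf z',\mathsf z)}.$$
In particular $B$ is symmetric. Taking $z=z'$ gives $D(W_0)$, and (5.2) gives
$$(Tg^{-L/2})(W_0)=\big(Q_{\mathsf z}(u_L)/Q_{\mathsf z}(v_L)\big)^{1/2}.$$
Note that $g^{\Delta a}S^{\Delta\epsilon}=g^{\Delta\tilde a}(Tg^{-L/2})^{\Delta\epsilon}$. In the product over $j$ the factors $\mathsf c$ and $D_*$ cancel, and what remains is $\mathcal C$.

*Flips in $1/D$.* Let $p(\xi)=\prod_i(\xi_i^*+\xi)$. Flipping $X$ multiplies $1/D$ by
$$\prod_{\xi\in X}b(\xi)\prod_{\{\xi,\xi'\}\subset X}\Big(\frac{\xi-\xi'}{\xi+\xi'}\Big)^2,\qquad b(\xi_i)=\prod_{l\ne i}\frac{\xi_l+\xi_i}{\xi_l-\xi_i}.$$
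Differentiating the identity $\prod_l(\xi_l-\xi)=p(-\xi)(1-\mathsf z\varphi_L(\xi))/Q_{\mathsf z}(\xi)$ at a root gives
$$b(\xi)=Q_{\mathsf z}(\xi)^2\,\frac{p(\xi)}{p(-\xi)}\,\frac{\varphi_L(\xi)}{2\xi\varphi_L'(\xi)}.$$

*Flips in $K$.* We have $\theta_{W_0(z')}=\theta_{W_*}Q_{\mathsf z'}$. By Proposition 5.1 (3) and (5), flipping $X$ over $z$ and $X'$ over $z'$ multiplies $K$ by
$$\frac{(z'-z)^{|X|/2}(z-z')^{|X'|/2}}{\prod_X\theta_{W_*}Q_{\mathsf z'}\,\prod_{X'}\theta_{W_*}Q_{\mathsf z}}\prod_{\xi\in X,\ \xi'\in X'}\frac{\xi+\xi'}{\xi-\xi'}.$$
Each level $j$ occurs in two kernels, where levels $0$ and $m+1$ are $W_*$. On its roots,
$$\frac{z_j}{\theta_{W_*}^2}=-\frac{\bar\theta_{W_*}}{\theta_{W_*}}=\frac{p(-\xi)}{p(\xi)},$$
which cancels the corresponding factor in $b$. The remaining powers of the $z$'s give the first two factors of $\gamma_j$.

*The other factors.* Each flip multiplies $e^{\Delta t_jE}g^{-\Delta\tilde a_j}$ by $\mathsf e_j(\xi)$. By (5.3), each pair of flips multiplies $Tg^{-L/2}$ by $-\mathsf z\,\varsigma(\xi)\varsigma(\xi')$. Collecting these factors gives $\mathcal D[1]$.

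Finally, the extra factor $P_*(\bar\beta)/P_W(\bar\beta)$ in (5.2) equals $1/Q_{\mathsf z}(v_L)$ at $W_0$. Each flip multiplies it by $(v_L+\xi)/(v_L-\xi)$. ∎

### 7.2. Estimates on the roots

**Lemma 7.2.** *There are $M,c,C>0$ such that the following hold for large $L$ and $|\mathsf z|=r_j$, at every root $\xi\in\Omega$ with $|\xi|\ge M$.*

1. *The four numbers $|1\pm\xi/u_L|$, $|1\pm\xi/v_L|$ lie between $c/|\xi|$ and $C|\xi|$.*
2. *$|\varphi_L'/\varphi_L|\ge|\xi|$ at $\xi$, and $|\varphi_L'/\varphi_L|\le C|\xi|$ within distance $c/|\xi|$ of $\xi$.*
3. *$|\mathsf e_j(\xi)|\le e^{-c|\xi|^3}$.*

*Moreover, for $\rho\ge1$ at most $C\rho^2$ roots have modulus less than $\rho$.*

*Proof.* Put $\zeta=\xi/\sqrt L$, $x=\operatorname{Re}\zeta>0$ and $\varrho=|1-\zeta^2|$. The root equation gives
$$\varrho^L\,|1-\xi^2/u_L^2|\,|1-\xi^2/v_L^2|=r_j|\xi|^2.$$
Since $1/u_L$ and $1/v_L$ are bounded, $\varrho^L\ge c|\xi|^{-2}$.

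Suppose that $|1-\xi^2/u_L^2|\le\frac12$. Since $u_L^2\le L$, we would have $\varrho\le1-u_L^2/(2L)\le1-|\zeta|^2/3$. Then $\varrho^L\le e^{-|\xi|^2/3}$, which is impossible for large $M$. Thus $|1-\xi^2/u_L^2|>\frac12$, and the same holds for $v_L$. This proves (1), and it gives $\varrho^L\le4r_j|\xi|^2$.

Given $\delta>0$, for large $M$ we therefore have
$$|\log\varrho|\le\frac{3\log|\xi|}L\le\delta|\zeta|^2.$$
The first inequality forces $|\zeta|\le2$ for large $L$. From $\varrho^2=1-2\operatorname{Re}\zeta^2+|\zeta|^4$ we then get $x\ge|\zeta|/2$ for small $\delta$. Part (2) follows from
$$\frac{\varphi_L'}{\varphi_L}=\frac{2\xi}{1-\zeta^2}+\frac2\xi+\frac{2\xi}{u_L^2-\xi^2}+\frac{2\xi}{v_L^2-\xi^2},$$
in which the last three terms are $O(1/|\xi|)$.

For (3), the identity $|1+\zeta|^2-|1-\zeta|^2=4x$ gives, for small $\delta$,
$$0\le\log\Big|\frac{1+\zeta}{1-\zeta}\Big|=\operatorname{arsinh}\frac{2x}\varrho\le2x-c|\zeta|^3.$$
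Since $\Delta\tilde a_j=\Delta\tau_jL^{3/2}+O(\sqrt L)$ and $\Delta\tau_j>0$, we obtain $\log|\mathsf e_j|\le-c|\xi|^3+C|\xi|$. This proves (3) after enlarging $M$.

For the last claim, apply Jensen's formula to the polynomial
$$(1-\xi^2/L)^L(1-\xi^2/u_L^2)(1-\xi^2/v_L^2)-\mathsf z\xi^2.$$
It equals $1$ at the origin and is bounded by $Ce^{2|\xi|^2}$. ∎

By the choice of $r$ and Hurwitz's theorem, the roots in any bounded set are simple for large $L$ and converge to the solutions of $\mathsf z\varphi=1$. On them, $|\varphi_L'|$ is bounded below. With Lemma 7.2 (2), this shows that the circles $|\mathsf z|=r_j$ consist of regular points.

**Lemma 7.3.** *For both choices of $\chi$ in Lemma 7.1, $\mathcal D^L[\chi]$ converges to the corresponding $\mathcal D[\chi]$, boundedly on the contours. The limits are entire in $\mathbf h$.*

*Proof.* Write $\langle\xi\rangle=1+|\xi|$. Two roots in $\Omega$ satisfy $|\xi+\xi'|\ge c$, because the segment from $\xi$ to $-\xi'$ crosses $\Gamma$. Roots of adjacent levels have different values of $|\varphi_L|$, so Lemma 7.2 (2) gives $|\xi-\xi'|\ge c/\langle\xi\rangle$. For bounded roots the same bound follows from $\varphi_L\to\varphi$.

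Schur's identity states that, for an even number of variables,
$$\prod_{i<l}\frac{y_i-y_l}{y_i+y_l}=\operatorname{Pf}\Big[\frac{y_i-y_l}{y_i+y_l}\Big].$$
Up to sign, the interaction factors in $\mathcal D^L$ therefore form the product of these Pfaffians over the sets $X_j\cup(-X_{j+1})$, for $0\le j\le m$, with $X_0=\emptyset$. The entries are bounded by $C\langle y_i\rangle^2\langle y_l\rangle^2$.

By Hadamard's inequality, the terms with $|X_j|=d_j$ have total absolute value at most
$$\prod_{j=1}^m\frac{d_j^{d_j/2}}{d_j!}\Big(C\sum_\xi\langle\xi\rangle^{6}\,|\mathsf w^L_j(\xi)|\Big)^{d_j}.$$
Here we used $|\chi(\xi)|\le C\langle\xi\rangle^2$. On the roots,
$$|\varsigma^L(\xi)|^2=\frac1{r_j}\Big|\frac{(1-\xi/u_L)(1+\xi/v_L)}{(1+\xi/u_L)(1-\xi/v_L)}\Big|,$$
so $(\varsigma^L)^{\pm1}$ grows at most polynomially. Lemma 7.2 now shows that the sums over $\xi$ are bounded and have uniformly small tails.

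The series is thus dominated, and each term converges. The limiting roots inherit these bounds, including $|e^{\frac23\Delta\tau_j\xi^3}|\le Ce^{-c|\xi|^3}$. So the limiting series converges locally uniformly for complex $\mathbf h$. ∎

### 7.3. Proof of Theorem 1.3

*Convergence.* For the full configuration, the limit $\Xi(\mathbf h)$ follows from Theorem 1.1 (1) and Lemmas 7.1 and 7.3.

For stationary data, let
$$\Psi_L(\mathbf a)=\mathbf I\Big[\frac{K(\cdot,W_*)}{\dot gzD_*}\Big].$$
The same lemmas give $\Psi_L(\mathbf a)/\sqrt L\to\Psi(\mathbf h)$. Multiplying the integrand by $g(W_1)$ has the same effect as lowering every $a_j$ by one. Hence, with $\mathbf 1=(1,\dots,1)$,
$$\mathbb P_\pi(\mathcal A)=\Psi_L(\mathbf a-\mathbf 1)-\Psi_L(\mathbf a). \tag{7.2}$$
The left side is monotone in $\mathbf a$, so $\Psi_L$ is convex in the direction $\mathbf 1$. When convex functions converge to a differentiable limit, their slopes converge. This gives $\mathbb P_\pi(\mathcal A_L)\to-\sum_j\partial_{h_j}\Psi$.

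*Tightness for stationary data.* Use $\log g$ as a coordinate on the branch $W_0(z)$. Let $J$ and $F_\eta^{(1)}$ be the derivatives of $E$ and $F_\eta$ at $W_*$ in this coordinate. Differentiating (4.1) gives
$$\mathbb E_\eta\big[k_t+F^{(1)}_{\eta_t}\big]=Jt+F^{(1)}_\eta. \tag{7.3}$$
Thus $\mathbb E_\pi k_t=Jt$. By (7.1) and $\kappa\neq0$ we have $J=\frac14+O(1/L)$.

Take $m=1$ and $t=4\tau L^{3/2}$. For fixed $L$, we have $\Psi_L(a)\to0$ as $a\to\infty$, as one sees on a circle where $|g|\ge2$. Summing (7.2) therefore gives $\Psi_L(a)=\mathbb E_\pi(H_t^\epsilon-a)_+$. Consequently
$$\mathbb E_\pi\big(H^\epsilon_t-t/4-\epsilon L/2\big)_+=O(\sqrt L),\qquad\epsilon=0,1.$$
For $\epsilon=0$, this bound and the value of the mean give $\mathbb E_\pi|k_t-t/4|=O(\sqrt L)$. The case $\epsilon=1$ then gives $\mathbb E_\pi(|\eta_t|-L/2)_+=O(\sqrt L)$. Exchanging particles with holes, and $\alpha$ with $\beta$, bounds the negative part in the same way. Both heights are therefore tight.

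*Tightness at the exit for the narrow wedge.* Run the full and stationary processes with the same clocks. The first dominates the second at every site, so $k_t^{\rm full}-k_t^\pi$ is nonnegative and nondecreasing. Its mean is at most its limiting mean as $t\to\infty$. By (7.3) and Proposition 6.2, that limit is
$$F^{(1)}_{\rm full}-\sum_\eta\pi(\eta)F_\eta^{(1)}=-\frac{d\,(\Theta/T)}{d\log g}\Big|_{W_*}.$$
On the branch $W_0(z)$, (5.2) gives
$$\frac\Theta T=\frac{\sqrt L\,(g-1)\,Q^L_{\mathsf z}(v_L)}{\kappa_L\mathsf z},$$
which is bounded uniformly for $|\mathsf z|\le r$. Its derivative in $\mathsf z$ at $0$ is therefore $O(1)$, while $d\log g/d\mathsf z=\kappa_L/\sqrt L$ there. The mean difference is $O(\sqrt L)$, and tightness follows from the stationary case. ∎

## Appendix A. Evaluation for small systems

**The case $L=1$.** The even selections are parametrized by $E\in\mathbb C$, and
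$$\alpha\beta g=(E+\alpha)(E+\beta),\qquad z=\alpha\beta g\,E(E+\alpha+\beta-1),\qquad D=\frac{dz}{dE},\qquad K=\frac{z-z'}{E-E'}.$$
The operator $\mathsf P$ takes the polynomial part of a function of $E$. Also $T=1+E/\alpha$ and $\Theta=1+E/(\alpha+\beta)$, and the latter is indeed $\pi(0)+\pi(1)T$. For $a\ge1$, Theorem 1.1 reads
$$\mathbb P_{\rm full}(k_t\ge a)=\oint\frac{dE}{2\pi{\rm i}\,E}\,e^{tE}\,\frac\beta{E+\beta}\Big(\frac{\alpha\beta}{(E+\alpha)(E+\beta)}\Big)^{a-1}.$$
This is the distribution function of a sum of $a$ exponentials of rate $\beta$ and $a-1$ exponentials of rate $\alpha$, as it should be.

**The case $L=2$, $\alpha=\beta=1$.** Here
$$\mathbb P_{\rm full}(k_t\ge1)=\oint\frac{dz}{2\pi{\rm i}\,z}\sum_{W\text{ even}}\frac{g^2e^{tE}}D,$$
and the even selections form two families. On the first,
$$g=\tfrac12(E+1)^2(E+2),\qquad z=\tfrac14E(E+1)^4(E+2),\qquad\frac{dz}D=\frac{dE}{2(E+1)}.$$
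It contributes $1-\frac12e^{-t}$. On the second, $E=-1$, $z=g^2$ and $D=-4g^2$, and it contributes $-\frac12e^{-t}$. The total is $1-e^{-t}$, the distribution function of the first exit time.

## References

- [ACS] A. Aggarwal, I. Corwin, D. Schmid. Periodic directed landscape. arXiv:2607.18104.
- [BL1] J. Baik, Z. Liu. Fluctuations of TASEP on a ring in relaxation time scale. *Comm. Pure Appl. Math.* 71 (2018).
- [BL2] J. Baik, Z. Liu. Multipoint distribution of periodic TASEP. *J. Amer. Math. Soc.* 32 (2019).
- [BC] G. Barraquand, I. Corwin. Stationary measures for the log-gamma polymer and KPZ equation in half-space. *Ann. Probab.* 51 (2023).
- [BCY] G. Barraquand, I. Corwin, Z. Yang. Stationary measures for integrable polymers on a strip. *Invent. Math.* 237 (2024).
- [BFO] D. Betea, P. L. Ferrari, A. Occelli. Stationary half-space last passage percolation. *Comm. Math. Phys.* 377 (2020).
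- [CN] N. Crampé, R. I. Nepomechie. Equivalent T-Q relations and exact results for the open TASEP. arXiv:1806.07748.
- [DSY] S. Das, E. Sorensen, Z. Yang. Invariant measures for half-space geometric LPP: classification and the one force–one solution principle. arXiv:2605.22787.
- [DZ] D. Dauvergne, L. Zhang. The directed landscape in half-space. arXiv:2604.10020.
- [DEHP] B. Derrida, M. R. Evans, V. Hakim, V. Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. *J. Phys. A* 26 (1993).
- [dGE] J. de Gier, F. H. L. Essler. Bethe ansatz solution of the asymmetric exclusion process with open boundaries. arXiv:cond-mat/0508707.
- [dGMRW] J. de Gier, W. Mead, D. Remenik, M. Wheeler. Pfaffian transition probability and correlation kernel of TASEP in half-space. arXiv:2512.02286.
- [GP] U. Godreau, S. Prolhac. Spectral gaps of open TASEP in the maximal current phase. arXiv:2005.04461.
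- [I] S. Iwao. Neutral-fermionic presentation of the K-theoretic Q-function. arXiv:1904.02279.
- [KT] A. Kresch, H. Tamvakis. Quantum cohomology of the Lagrangian Grassmannian. *J. Algebraic Geom.* 12 (2003).
- [LM] A. Lazarescu, K. Mallick. An exact formula for the statistics of the current in the TASEP with open boundaries. arXiv:1104.5089.
- [Li] Z. Liu. Height fluctuations of stationary TASEP on a ring in relaxation time scale. *Ann. Inst. Henri Poincaré Probab. Stat.* 54 (2018).
- [MQR] K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. *Acta Math.* 227 (2021).
- [P1] S. Prolhac. Finite-time fluctuations for the totally asymmetric exclusion process. *Phys. Rev. Lett.* 116 (2016).
- [P2] S. Prolhac. Approach to stationarity for the KPZ fixed point with boundaries. arXiv:2407.07012.
- [S] G. M. Schütz. Exact solution of the master equation for the asymmetric exclusion process. *J. Stat. Phys.* 88 (1997).
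- [Ze] J. Zeng. Stationary half-space geometric last passage percolation. arXiv:2507.11887.
- [Zh] X. Zhang. TASEP in half-space. arXiv:2409.09974.
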